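# CLASSICAL SPIN SYSTEMS ON $\mathbb Z^d$ WHOSE REGULAR STATIONARY STATES ARE MIXTURES OF GIBBS STATES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study translation invariant Hamiltonians of classical spins on $\mathbb Z^d$ lying in the closure $\overline{\mathcal A}$ of those conjugate to free precession by a local canonical map. The interactions are smooth and decay at any prescribed rate. For a generic Hamiltonian in $\overline{\mathcal A}$, every stationary state with bounded entropy per site, translation invariant or not, is a mixture of Gibbs states. Each Gibbs state is ergodic in time, and the same Hamiltonian is ergodic on almost every energy level of every finite periodic box. The dynamics contains no noise, and $d$ is arbitrary.

## Introduction

Consider the space $\Omega=M^{\mathbb Z^d}$, $d\ge1$, where $M=(S^2)^4$: each site carries four classical spins. Let $\lambda$ be the product of the normalized areas, $\tau_x$ the translations, and $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. An *interaction* is a sequence $\Phi=(\Phi_n)_{n\ge0}$ of real functions $\Phi_n\in C^\infty(M^{\Lambda_n})$. Its formal Hamiltonian is
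$$H=\sum_{x\in\mathbb Z^d}\sum_{n\ge0}\Phi_n\circ\tau_x .$$
Fix weights $w_n\ge5^n$, growing as fast as one likes. Let $\mathcal B$ be the Fréchet space of interactions for which all the norms $\|\Phi\|_r=\sum_nw_n\|\Phi_n\|_{C^r}$ are finite. Each $\Phi\in\mathcal B$ defines a Hamiltonian flow $\varphi_t^\Phi$ on $\Omega$. A *state* is a probability measure on $\Omega$. It is *stationary* if the flow preserves it.

The ergodic hypothesis for an infinite system asserts that its only reasonable stationary states are the mixtures of Gibbs states. Some restriction is needed, since spatially periodic configurations always carry stationary states. The usual restriction is translation invariance together with finite entropy per site. In this form the hypothesis is a basic input of the relative entropy method for hydrodynamic limits [OVY]. Finding any deterministic Hamiltonian system that satisfies it is described as a major open problem in [BO, Section 1].

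We shall need much less from a state. Let $\mathrm{Ent}_n(\nu)$ be the relative entropy of the marginal of $\nu$ on $\Lambda_n$ with respect to that of $\lambda$. Fix any sequence $a_n\ge|\Lambda_n|$, and call $\nu$ *regular* if
$$\sup_n\ \mathrm{Ent}_n(\nu)/a_n<\infty .$$
No translation invariance is required.

Let $\mathcal A\subset\mathcal B$ be the set of finite range analytic interactions whose flow is conjugate, by a local canonical map, to a free precession of the spins (see Section 1.2). Its closure $\overline{\mathcal A}$ is a Baire space. A property is *generic* if it holds on a dense $G_\delta$-subset of $\overline{\mathcal A}$.

**Theorem A.** *For a generic $\Phi\in\overline{\mathcal A}$ the following holds.*

(i) *For each $\beta\in\mathbb R$ there is exactly one Gibbs state $\gamma_\beta$ at inverse temperature $\beta$. It is regular, stationary, and ergodic for the flow.*

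(ii) *Every regular stationary state equals $\int\gamma_\beta\,\pi(d\beta)$ for some probability measure $\pi$ on $\mathbb R$.*

The next result concerns initial states that are not stationary. Write $\mathcal E_T^\Phi(s)=\frac1T\int_0^T\delta_{\varphi^\Phi_t(s)}\,dt$ for the empirical measure of an orbit.

**Theorem B.** *For a generic $\Phi\in\overline{\mathcal A}$ the following holds.*

(i) *There are times $T_j\to\infty$ such that, for every regular $\nu$ and $\nu$-almost every $s$, the weak-$*$ distance from $\mathcal E^\Phi_{T_j}(s)$ to $\{\gamma_\beta:\beta\in\mathbb R\}$ tends to zero.*

(ii) *If $\nu$ is translation invariant with finite entropy per site, then every limit point of $\frac1T\int_0^T(\varphi_t^\Phi)_*\nu\,dt$ as $T\to\infty$ is a mixture of the states $\gamma_\beta$, $\beta\in\mathbb R$.*

The same interactions satisfy Boltzmann's original hypothesis, for all sizes of the system at once. The $L$-periodic configurations form a symplectic manifold $\Omega_L=M^{(\mathbb Z/L)^d}$. On it the flow has the Hamiltonian $H_L=\sum_{x\in[0,L)^d}\sum_n\Phi_n\circ\tau_x$.

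**Theorem C.** *For a generic $\Phi\in\overline{\mathcal A}$ and every $L\ge1$, each flow invariant function in $L^2(\Omega_L)$ is a function of $H_L$.*

Since $\mathcal A$ contains the free systems, such interactions exist arbitrarily close to them. All the terms $\Phi_n$ can be taken real-analytic (Lemma 6.1). The examples are specially constructed: we prove nothing about finite range interactions, or about a given model such as the Heisenberg model.

Let us recall some related results. For Hamiltonian systems with added conservative noise, translation invariant stationary states of finite entropy were classified by Olla, Varadhan and Yau [OVY], by Fritz, Funaki and Lebowitz [FFL], and by Liverani and Olla [LO]. Without noise, Gurevich and Suhov [GS] treated states assumed in advance to be Gibbsian for a potential of a special class. The ideal gas has strong ergodic properties in equilibrium [VS], but it has many other stationary states.

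More recently, Kapustin [Kap] proved that certain classical lattice systems in discrete time drive a large class of initial states to infinite temperature. No energy is conserved there. Pozzoli and Raquépas [PR] study conservation of energy and entropy per site, in connection with the approach to equilibrium. In finite volume, ergodicity is known for hard balls (see [Si]), while it fails for generic smooth Hamiltonians [MM]. We know of no published example of an autonomous Hamiltonian lattice system with property (ii) of Theorem A, even for translation invariant states.

Our method is approximation by conjugation, due to Anosov and Katok [AK]. We use the Hamiltonian version of Katok [K], in which the frequencies of a torus action are varied, and the category argument of Fathi and Herman [FH]. Large shears are controlled through an oscillatory integral, as in Saprykina [Sa, Lemma 5.1]. The point to be added is that translation invariant canonical maps can imitate independent random collisions *with arbitrary precision, while their range stays fixed*. This allows the exceptional sets to beat any prescribed entropy bound.

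## 1. Definitions and plan of the proof

**1.1. Flows and Gibbs states.** On a sphere with coordinates $(S^1,S^2,S^3)$ we use the action $I=(1+S^3)/2\in[0,1]$ and the angle $\theta\in\mathbb T=\mathbb R/\mathbb Z$, with $\{\theta,I\}=1$. Thus
$$z:=S^1+iS^2=2\sqrt{I(1-I)}\,e^{2\pi i\theta},$$
and the normalized area is $dI\,d\theta$. On $M$ we write $I=(I_1,\dots,I_4)$ and $\theta=(\theta_1,\dots,\theta_4)$.

A *local function* is a smooth function of finitely many sites. Its $C^r$ norm is the largest supremum norm obtained by applying at most $r$ infinitesimal rotations, each of a single spin about a coordinate axis. We use the maximum norm on $\mathbb Z^d$.

The generator of $\Phi$ acts on local functions by $\mathcal L_\Phi f=\sum_{x,n}\{f,\Phi_n\circ\tau_x\}$. In the metric $\rho(s,s')=\sup_x2^{-|x|}|s_x-s'_x|$, the corresponding vector field has Lipschitz constant at most
$$C\sum_n|\Lambda_n|^24^n\|\Phi_n\|_{C^2}\le C'\|\Phi\|_2 .$$
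So the flow exists, as a limit of flows with the spins outside a large box frozen. It is unique and commutes with translations. By Gronwall's inequality,
$$\Phi^i\to\Phi\quad\Longrightarrow\quad\varphi_t^{\Phi^i}\to\varphi_t^\Phi\ \text{ uniformly on $\Omega$ and for bounded $t$.}\tag{1.1}$$

For finite $\Lambda$, let $H_\Lambda$ be the sum of the terms $\Phi_n\circ\tau_x$ for which $x+\Lambda_n$ meets $\Lambda$. For $\beta\in\mathbb R$, the set $\mathcal G(\beta,\Phi)$ of *Gibbs states* consists of the states under which, for every $\Lambda$, the conditional law of $s_\Lambda$ given the other sites has density proportional to $e^{-\beta H_\Lambda}$.

A *ground configuration* is one that minimizes every $H_\Lambda$ among its modifications in $\Lambda$. Let $\mathcal G(+\infty,\Phi)$ be the set of states carried by ground configurations, and put $\mathcal G(-\infty,\Phi)=\mathcal G(+\infty,-\Phi)$.

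Fix local functions $f_1,f_2,\dots$ dense in the unit ball of $C(\Omega)$. The weak-$*$ topology on states is given by
$$\operatorname{dist}(\nu,\nu')=\sum_i2^{-i}|\nu(f_i)-\nu'(f_i)| .$$

**1.2. The set $\mathcal A$.** For $\alpha\in(0,1)$ put
$$\omega=(\alpha,1-\alpha,\alpha,1-\alpha),\qquad\omega'=(1,-1,1,-1),\qquad E_\alpha=\omega\cdot I,\qquad E'=\omega'\cdot I .$$
We also regard $E_\alpha$ and $E'$ as functions on $\Omega$ depending on the site $0$. For $t=(t_1,t_2)\in\mathbb T^2$, let $R_t$ add $(t_1,t_2,t_1,t_2)$ to the angles at every site. The *free* interaction, whose only term is $E_\alpha$, has the flow $R^\alpha_t=R_{(\alpha t,(1-\alpha)t)}$.

For $\beta\in\mathbb R$, its only Gibbs state is the product measure $\mu_\beta$ with one-site density proportional to $e^{-\beta E_\alpha}$. For $\beta=\pm\infty$ it is a Dirac mass $\mu_{\pm\infty}$. The curve $\beta\mapsto\mu_\beta$ is continuous on $[-\infty,\infty]$.

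Divide each site $x$ into two *half-sites*: $(x,0)$ carries the spins $1,2$, and $(x,1)$ carries the spins $3,4$. The *energy* $\eta_y\in[0,1]$ of a half-site $y$ is $\alpha I_1+(1-\alpha)I_2$ or $\alpha I_3+(1-\alpha)I_4$, respectively.

For $v\in\mathbb Z^d$, the *$v$-pairs* $\{(x,0),(x+v,1)\}$ partition the half-sites, and each pair has phase space $M$. If $\kappa$ is an analytic symplectic diffeomorphism of $M$, the *gate* $\kappa^v:\Omega\to\Omega$ applies $\kappa$ to every $v$-pair. A *circuit of type* $\mathbf v=(v_1,\dots,v_r)$ is a composition
$$k=\kappa_r^{v_r}\circ\dots\circ\kappa_1^{v_1}.$$
Circuits form a group. They commute with translations and preserve $\lambda$ and Poisson brackets. They act in the same way on each $\Omega_L$. We shall use the following observation.

*Remark 1.1.* If $f$ depends only on $\Lambda_n$, then $f\circ k$ and $f\circ k^{-1}$ depend only on $\Lambda_{n+|v_1|+\dots+|v_r|}$, whatever the maps $\kappa_i$ are.

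We call $k$ an *$\alpha$-circuit* if $E_\alpha\circ\kappa_i=E_\alpha$ for all $i$. An $\alpha$-circuit commutes with $R_t^\alpha$.

The set $\mathcal A$ consists of the interactions with finitely many non-zero terms, all analytic, such that
$$\varphi_t^\Phi=h\circ R_t^\alpha\circ h^{-1}$$
for some $\alpha\in(0,1)$ and some circuit $h$. We call $(\alpha,h)$ *data* for $\Phi$.

**1.3. Main construction.** Let $\Phi\in\mathcal A$ have data $(\alpha,h)$, let $k$ be an $\alpha$-circuit, and put $g=h\circ k$. Then $(\alpha,g)$ are also data for $\Phi$. For $\alpha'\in(0,1)$ define
$$\Phi'=\Phi+(\alpha'-\alpha)\,E'\circ g^{-1}.\tag{1.2}$$
The new term is placed at a sufficiently large index $n$, chosen before $\alpha'$ and beyond the non-zero terms of $\Phi$.

Since $g$ preserves brackets and commutes with translations,
$$(\mathcal L_{\Phi'}f)\circ g=\sum_x\{f\circ g,\,(E_\alpha+(\alpha'-\alpha)E')\circ\tau_x\}.$$
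Hence $\Phi'$ belongs to $\mathcal A$ and has data $(\alpha',g)$. However complicated $k$ is, $\Phi'\to\Phi$ in $\mathcal B$ as $\alpha'\to\alpha$.

Put $Qf=\int_{\mathbb T^2}f\circ R_t\,dt$. If $\alpha'$ is irrational, the line of direction $(\alpha',1-\alpha')$ is equidistributed in $\mathbb T^2$. So for continuous $f$,
$$\frac1T\int_0^Tf\circ\varphi_t^{\Phi'}dt\ \longrightarrow\ Q(f\circ g)\circ g^{-1}\quad\text{uniformly as }T\to\infty.\tag{1.3}$$
Our task is to choose $k$ so that the right-hand side is close to a thermal average.

**1.4. Plan of the article.** Write $U_kf=f\circ k$. Let $P_v$ be the conditional expectation, with respect to $\lambda$, given the total energies of all the $v$-pairs. Put $P_{\mathbf v}=P_{v_1}\cdots P_{v_r}$. These operators describe random collisions. In Section 2 we imitate them by circuits.

**Theorem 1.1.** *Let $\alpha$ be rational. For every type $\mathbf v$, the operator $P_{\mathbf v}$ lies in the strong closure of*
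$$\{QU_k:\ k\text{ is an $\alpha$-circuit of type }\mathbf v\}.$$
*This holds on $L^2(\Omega,\lambda)$ and on each $L^2(\Omega_L)$.*

In Section 3 we show that suitable collisions produce local equilibrium, uniformly in the initial configuration.

**Theorem 1.2.** *Let $\alpha\in(0,1)$, let $\mathcal F$ be a finite set of local functions, and let $\varepsilon>0$. There is a type $\mathbf v$ such that, for $\lambda$-almost every $s$, some $\beta\in[-\infty,\infty]$ satisfies*
$$|P_{\mathbf v}f(s)-\mu_\beta(f)|<\varepsilon\quad\text{for all }f\in\mathcal F .$$

Section 4 controls Gibbs states under perturbation, uniformly in the temperature.

**Theorem 1.3.** *Let $\Phi\in\mathcal A$ have data $(\alpha,h)$, and let $\varepsilon>0$. For all $\Psi$ in a neighborhood of $\Phi$ in $\overline{\mathcal A}$ and all $\beta\in[-\infty,\infty]$, the set $\mathcal G(\beta,\Psi)$ is non-empty and lies within distance $\varepsilon$ of $h_*\mu_\beta$.*

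Section 5 combines these three results. Theorems A, B and C are proved in Section 6.

## 2. Circuits imitating random collisions

In this section $\alpha$ is rational. The arguments apply equally to $\Omega$ and to $\Omega_L$. Let $\mathcal K$ be the group of analytic symplectic diffeomorphisms of $M$ preserving $E_\alpha$.

**Proposition 2.1.** *For every $v$, the operator $P_v$ lies in the strong closure of $\{QU_{\kappa^v}:\kappa\in\mathcal K\}$.*

*Proof of Theorem 1.1.* We use induction on the length $r$ of $\mathbf v$. The case $r=1$ is the proposition. Put $P'=P_{v_1}\cdots P_{v_{r-1}}$. By the inductive hypothesis, the closure in question contains $P'U_{\kappa^{v_r}}$ for each $\kappa\in\mathcal K$. The energies are invariant under $R_t$, so $P'=P'Q$. By the proposition, the operators $P'QU_{\kappa^{v_r}}$ approximate $P'P_{v_r}$. □

The shift of the half-sites $(x,1)$ by $v$ preserves $\lambda$ and commutes with $R_t$. So it suffices to prove the proposition for $v=0$. We then write $\kappa$ for $\kappa^0$.

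Call $\ell\in\mathbb Z^4$ *admissible* if $\ell\cdot\omega=0$, $\ell\cdot\omega'\ne0$, and no entry of $\ell$ vanishes. The space $\omega^\perp$ is rational, and its integer points cannot be covered by finitely many proper subspaces. Hence the admissible vectors span $\omega^\perp$.

For admissible $\ell$, consider the polynomial
$$Z_\ell=\prod_{\ell_i>0}z_i^{\ell_i}\prod_{\ell_i<0}\bar z_i^{\,|\ell_i|}=c_\ell(I)e^{2\pi i\ell\cdot\theta},\qquad c_\ell>0\text{ on }(0,1)^4 .$$
Let $g_\ell^\sigma$ be the Hamiltonian flow of $\operatorname{Re}Z_\ell$. It lies in $\mathcal K$ because $\ell\cdot\omega=0$. The group $\mathcal K$ also contains the shears
$$\Theta_n:\ (\theta_i,I_i)\mapsto(\theta_i+nI_i^2,\,I_i),\qquad i=1,\dots,4,$$
which are generated by $\frac13\sum I_i^3$. Let $\Pi$ be the conditional expectation given all the actions.

The operator $Q$ averages over two angles, while $\Pi$ averages over all of them. The next lemma shows that a large shear makes up the difference.

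**Lemma 2.1.** *Let $g=g_\ell^\sigma$, where $\ell$ is admissible and $\sigma\ne0$ is small enough, depending only on $\ell$. Then $QU_gU_{\Theta_n}\to QU_g\Pi$ strongly as $n\to\infty$.*

*Proof.* Let $Y=\omega'\cdot\partial_\theta$, an analytic vector field on $M$. Hamilton's equations give
$$I\circ g_\ell^\sigma=I+u_\sigma\ell,\qquad u_\sigma=2\pi\int_0^\sigma\operatorname{Im}Z_\ell\circ g_\ell^t\,dt .$$
As $\sigma\to0$, we have $\sigma^{-1}Yu_\sigma\to4\pi^2(\ell\cdot\omega')\operatorname{Re}Z_\ell$. So $Yu_\sigma\not\equiv0$ for small $\sigma\ne0$. Fix such a $\sigma$.

For $m\in\mathbb Z^4$ put $\psi_m=\sum_im_i(I_i\circ g)^2$. Then
$$Y\psi_m=2\Big(\sum_im_i\ell_i\,I_i\circ g\Big)\,Yu_\sigma .$$
If $m\neq0$, both factors are non-zero analytic functions on the connected manifold $M$. Hence $Y\psi_m\not\equiv0$.

It suffices to test the convergence on functions $f=b\exp(2\pi i\sum_xm_x\cdot\theta_x)$, where the sum is finite and $b$ is a bounded function of finitely many actions. If all $m_x$ vanish, then $U_{\Theta_n}f=f=\Pi f$. Otherwise $\Pi f=0$, and
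$$U_gU_{\Theta_n}f=(f\circ g)\,e^{2\pi in\psi},\qquad\psi(s)=\sum_x\psi_{m_x}(s_x).$$

The derivative of $\psi$ along the circle action $R_{(t,-t)}$ is $\sum_x(Y\psi_{m_x})(s_x)$. The summands have mean zero and depend on different sites, so they are orthogonal. At least one is non-zero. The sum is analytic, and is therefore non-zero almost everywhere.

Thus, for almost every $s$, the analytic function $t\mapsto\psi(R_{(t,-t)}s)$ is non-constant. It sends absolutely continuous measures on the circle to absolutely continuous measures on $\mathbb R$. By the Riemann–Lebesgue lemma,
$$\int_0^1(f\circ g)(R_{(t,-t)}s)\,e^{2\pi in\psi(R_{(t,-t)}s)}\,dt\to0 .$$
By bounded convergence this holds in $L^2$. Applying $Q$ gives $QU_gU_{\Theta_n}f\to0$. □

We shall use Halperin's theorem [H]: the powers of a product of finitely many orthogonal projections converge strongly to the orthogonal projection onto the intersection of their ranges.

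*Proof of Proposition 2.1.* Let $\mathcal S$ be the strong closure of $\{QU_\kappa:\kappa\in\mathcal K\}$. It is stable under right multiplication by each $U_\kappa$. The subset $\mathcal S'=\{B\in\mathcal S:B\Pi=B\}$ is closed, and by Lemma 2.1 it contains an operator $B_0=QU_{g_0}\Pi$ with $g_0\in\mathcal K$.

A contraction $c$ of $L^2(M)$ with $c1=1$ has a tensor power $c^\otimes$ over all sites, which is again a contraction. The map $c\mapsto c^\otimes$ is strongly continuous, as one checks on finite products of one-site functions. Let $\mathcal C$ be the set of such $c$ with $\mathcal S'c^\otimes\subset\mathcal S'$. It is a strongly closed semigroup.

Let $\Pi_0$ be the average over the angles on $M$. For $g$ as in Lemma 2.1, put $c_g=\Pi_0U_g\Pi_0$. If $B\in\mathcal S'$, then $B=B\Pi Q$, so
$$BU_gU_{\Theta_n}\to B\Pi U_g\Pi=Bc_g^\otimes .$$
Hence $c_g\in\mathcal C$.

A rotation of the angles that changes $\ell\cdot\theta$ by $1/2$ conjugates $g$ to $g^{-1}$. Therefore $c_g$ is self-adjoint, and the powers of $c_g^2$ converge to the projection onto the fixed space $N_g$ of $c_g^2$. This projection belongs to $\mathcal C$. Let $N$ be the intersection of the spaces $N_g$, over all admissible $\ell$ and all small rational $\sigma\neq0$. By Halperin's theorem and a decreasing limit, the projection onto $N$ belongs to $\mathcal C$.

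We claim that $N$ consists of the functions of $E_\alpha$. These are clearly in $N$. Conversely, let $f\in N$. Then $\|c_gf\|=\|f\|$, which forces both $f$ and $f\circ g$ to be functions of $I$. Write $f=F(I)$ and let $\sigma\to0$. In the sense of distributions on $(0,1)^4\times\mathbb T^4$,
$$\frac{f\circ g_\ell^\sigma-f}{\sigma}\ \longrightarrow\ 2\pi c_\ell(I)\sin(2\pi\ell\cdot\theta)\ \ell\cdot\nabla F .$$
The left-hand side does not depend on $\theta$, so $\ell\cdot\nabla F=0$. The admissible vectors span $\omega^\perp$, and the level sets of $\omega\cdot I$ in the cube are convex. So $F$ is a function of $\omega\cdot I$, as claimed.

The tensor power of the projection onto $N$ is therefore $P_0$. Thus $\mathcal S$ contains $B_0P_0=QU_{g_0}\Pi P_0=P_0$. □

## 3. Local equilibrium

The operators $P_v$ define an energy exchange process of the kind studied in [KMP]. We treat it by monotone coupling, as is usual for attractive particle systems [L].

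Under $\lambda$, the energies $\eta_y$ are independent. Their common density $q$ is the convolution of the uniform densities on $[0,\alpha]$ and $[0,1-\alpha]$, so it is log-concave. Given that a pair has total energy $e\in(0,2)$, its first energy has density proportional to $a\mapsto q(a)q(e-a)$. Let $X(e,u)$, $0<u<1$, be the quantile function of this law. Put $X(0,u)=0$ and $X(2,u)=1$.

**Lemma 3.1.** *We have $X(e,u)+X(e,1-u)=e$. If $u$ is uniformly distributed, then*
$$\mathbb EX(e,u)=\frac e2,\qquad\mathbb E|X(e,u)-X(e',u)|=\frac{|e-e'|}2 .$$

*Proof.* The first two statements follow from the symmetry of the law about $e/2$. For the last one it suffices to know that $X(e,u)$ is non-decreasing in $e$. This is a case of Efron's theorem [E]. Indeed, for $e<e'$ and $a<a'$, log-concavity gives
$$q(e-a)q(e'-a')\ge q(e-a')q(e'-a).$$
So the two laws have a monotone likelihood ratio, and their quantiles are ordered. □

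A *$v$-step* replaces the energies of each $v$-pair, of total $e$, by $X(e,u)$ and $X(e,1-u)$. It uses a fresh independent uniform variable $u$ for each pair. Under $\mu_\beta$, the energies are independent with density proportional to $e^{-\beta a}q(a)$, or constant if $\beta=\pm\infty$. Every step preserves this law. As $\beta$ runs through $[-\infty,\infty]$, the mean energy of a half-site takes every value in $[0,1]$.

For a local function $f$, let $\bar f(\eta)$ be its conditional expectation given all the energies. Given its energy, a half-site has uniform angles and its actions are uniform on a segment. This description is the same under $\lambda$ and $\mu_\beta$, and shows that $\bar f$ is continuous. For $\lambda$-almost every $s$,
$$P_{\mathbf v}f(s)=\mathbb E\bar f(\eta^{\rm fin}),\tag{3.1}$$
where $\eta^{\rm fin}$ is obtained from $\eta(s)$ by the steps $v_1,\dots,v_r$, in this order.

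Let $\mathbf e_1,\dots,\mathbf e_d$ be the basis of $\mathbb Z^d$. Let $\mathbf w_N$ consist of $N$ repetitions of $(0,\mathbf e_1,0,\mathbf e_2,\dots,0,\mathbf e_d)$, followed by $0$. We write $\langle p,\eta\rangle=\sum_yp(y)\eta_y$.

**Lemma 3.2.** *Let $\zeta$ be obtained from a deterministic $\eta$ by the steps $\mathbf w_N$.*

(a) *We have $\mathbb E\zeta_y=\langle p_y^N,\eta\rangle$, where the $p^N_y$ are finitely supported probability vectors that do not depend on $\eta$. As $N\to\infty$, $\sup_y\|p_y^N\|_2\to0$, and $\|p_y^N-p_{y'}^N\|_1\to0$ for all $y,y'$.*

(b) *For every finitely supported $p$, $\operatorname{Var}\langle p,\zeta\rangle\le\|p\|_2^2$.*

*Proof.* Let $A_v$ average a function of the half-sites over each $v$-pair. By Lemma 3.1, a $v$-step acts on means by $A_v$. On functions taking equal values at $(x,0)$ and $(x,1)$, the operator $A_0A_{\mathbf e_i}$ is convolution with $(\frac14,\frac12,\frac14)$ in the direction $\mathbf e_i$. Hence
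$$p^N_{(x,j)}(x',j')=\frac12\prod_{i=1}^d4^{-N}\binom{2N}{N+x_i'-x_i}.$$
The binomial law is unimodal and its largest atom tends to zero. This gives (a).

For (b), write $\mathbf w_N=(v_1,\dots,v_r)$ and $p_j=A_{v_{j+1}}\cdots A_{v_r}p$. If $\eta^j$ is the configuration after $j$ steps, then $\langle p_j,\eta^j\rangle$ is a martingale. The conditional variance of its $j$-th increment is at most
$$\frac14\sum_{v_j\text{-pairs }\{y,y'\}}(p_j(y)-p_j(y'))^2=\frac12\big(\|p_j\|_2^2-\|p_{j-1}\|_2^2\big).$$
Summing over $j$ gives (b). □

*Proof of Theorem 1.2.* Let $\Delta$ be a finite non-empty set of half-sites on which all $f\in\mathcal F$ depend. By uniform continuity there is $\delta\in(0,1)$ such that, for any two random configurations of energies,
$$\max_{y\in\Delta}\mathbb E|\eta_y-\xi_y|\le3\delta\quad\Longrightarrow\quad\max_{f\in\mathcal F}|\mathbb E\bar f(\eta)-\mathbb E\bar f(\xi)|<\varepsilon.\tag{3.2}$$

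*Step 1: choice of the type.* The map $\chi(b)=b-b^2/2+\delta^2/2$ is increasing on $[0,1]$, and its iterates $\chi^j(1)$ decrease to $\delta$. We make four choices, in the following order.

1. Take $r$ with $\chi^r(1)\le2\delta$, and put $c=\delta^2/(2^{r+1}|\Delta|)$.
2. Take $N$ with $\|p_y^N\|_2\le c$ for all $y$.
3. Take $v_1,\dots,v_r$ with $|v_{j+1}|>2l_j$ for $0\le j<r$, where $l_j=dN+|v_1|+\dots+|v_j|$. Put $K_r=\Delta$, and let $K_{j-1}$ be the union of the $v_j$-pairs meeting $K_j$. Then $|K_0|\le2^r|\Delta|$.
4. Fix a half-site $o$. Take $N'$ with $\|p_{y'}^{N'}-p_o^{N'}\|_1\le c$ whenever $y'$ lies in the support of some $p_y^N$, $y\in K_0$.

The required type is $\mathbf v=(\mathbf w_{N'},\mathbf w_N,v_1,\dots,v_r)$.

*Step 2: coupling with equilibrium.* Start from any deterministic configuration of energies, and let $\zeta$ be the result of the steps $\mathbf w_{N'}$. Choose $\beta$ so that the mean energy of a half-site under $\mu_\beta$ is $\bar e=\mathbb E\zeta_o$. Let $\xi$ be independent of $\zeta$, with the law of the energies under $\mu_\beta$.

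Apply the remaining steps to both $\zeta$ and $\xi$, using the same uniform variables. Let $D_y^j$ be the difference of the two energies at $y$ after the steps $\mathbf w_N,v_1,\dots,v_j$. Put
$$m_y^j=\mathbb E[D_y^j\mid\zeta],\qquad b_y^j=\mathbb E\big[\,|D_y^j|\ \big|\ \zeta\big].$$
Then $m_y^0=\langle p_y^N,\zeta\rangle-\bar e$. For $y\in K_0$, Lemma 3.2 shows that this variable has standard deviation at most $c$, and mean at most $c$ in absolute value. By Markov's inequality, the event
$$|m_y^0|\le\delta\quad\text{for all }y\in K_0\tag{3.3}$$
has probability at least $1-2c|K_0|/\delta\ge1-\delta$.

*Step 3: contraction.* Let $\{y,y'\}$ be a $v_{j+1}$-pair. Given $\zeta$, the variable $D^j_y$ is a function of the coordinates of $\xi$ and of the uniform variables located within distance $l_j$ of $y$. Since $|v_{j+1}|>2l_j$, the variables $D_y^j$ and $D_{y'}^j$ are conditionally independent.

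For $a,a'\in[-1,1]$, one checks by considering the signs that
$$|a+a'|\le|a|+|a'|-|a||a'|+aa' .$$
Together with Lemma 3.1, this gives
$$m_y^{j+1}=\tfrac12(m_y^j+m_{y'}^j),\qquad b_y^{j+1}\le\tfrac12\big(b_y^j+b_{y'}^j-b_y^jb_{y'}^j+m_y^jm_{y'}^j\big).$$
The function $b+b'-bb'$ is non-decreasing in each variable on $[0,1]^2$. On the event (3.3), induction therefore gives $|m_y^j|\le\delta$ and $b_y^j\le\chi^j(1)$ for $y\in K_j$.

Hence $\mathbb E|D_y^r|\le3\delta$ for $y\in\Delta$. The process started from $\xi$ has kept its law, so (3.1) and (3.2) finish the proof. □

## 4. Gibbs states

**Lemma 4.1.** *Suppose that $\Phi^i\to\Phi$ in $\mathcal B$, $\beta_i\to\beta$ in $[-\infty,\infty]$, and $\nu_i\in\mathcal G(\beta_i,\Phi^i)$ converge to $\nu$. Then $\nu\in\mathcal G(\beta,\Phi)$.*

*Proof.* For each $\Lambda$, the continuous functions $H_\Lambda^i$ converge uniformly to $H_\Lambda$. If $\beta$ is finite, the equations defining Gibbs states pass to the limit.

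Let $\beta=+\infty$ and $\varepsilon>0$. The functions $H^i_\Lambda$ are uniformly Lipschitz in $s_\Lambda$. So the set of $s_\Lambda$ where $H_\Lambda^i$ is within $\varepsilon$ of its minimum has volume bounded below, uniformly in $i$ and in the other sites. Hence
$$\nu_i\Big\{H_\Lambda^i-\min_{s_\Lambda}H_\Lambda^i>2\varepsilon\Big\}\le C_{\Lambda,\varepsilon}\,e^{-\beta_i\varepsilon}\to0 .$$
It follows that the open set $\{H_\Lambda-\min_{s_\Lambda}H_\Lambda>3\varepsilon\}$ is $\nu$-null. The case $\beta=-\infty$ is symmetric. □

**Lemma 4.2.** *If $\Phi\in\mathcal A$ has data $(\alpha,h)$, then $\mathcal G(\beta,\Phi)=\{h_*\mu_\beta\}$ for every $\beta\in[-\infty,\infty]$.*

*Proof.* Let $\beta$ be finite. A state is Gibbs if and only if it satisfies the classical KMS condition
$$\nu(\{f,u\})=-\beta\,\nu(f\,\mathcal L_\Phi u)\quad\text{for all local }f,u.\tag{4.1}$$
This is known (see [DV]), and we recall the reason. A Gibbs state satisfies (4.1) by integration by parts. Conversely, replace $f$ by $fe^{\beta H_\Lambda}$ in (4.1), and let $u$ be a coordinate of a spin in $\Lambda$. We get $\nu(e^{\beta H_\Lambda}\{f,u\})=0$. So $e^{\beta H_\Lambda}\nu$ is invariant under all rotations of each spin in $\Lambda$, which is the Gibbs property.

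The circuit $h$ preserves brackets and local functions, and it conjugates $\mathcal L_\Phi$ to the free generator. So $\nu$ satisfies (4.1) exactly when $h^{-1}_*\nu$ satisfies it for the free interaction, that is, when $h_*^{-1}\nu=\mu_\beta$.

For $\beta=\pm\infty$, note that $\Phi$ has the same generator as the interaction with the single term $E_\alpha\circ h^{-1}$. Their functions $H_\Lambda$ thus have the same derivatives in $s_\Lambda$. So the two interactions assign the same energy difference to any two configurations that differ at finitely many sites. Both $h$ and $h^{-1}$ preserve this relation between configurations. Hence $s$ is a ground configuration of $\pm\Phi$ if and only if $h^{-1}s$ is one of $\pm E_\alpha$. □

*Proof of Theorem 1.3.* The sets $\mathcal G(\beta,\Psi)$ are non-empty for $\Psi\in\overline{\mathcal A}$, by the two lemmas and compactness. If the other assertion failed, we could find $\Psi^i\to\Phi$, $\beta_i\to\beta$ and $\nu_i\in\mathcal G(\beta_i,\Psi^i)$ converging to some $\nu$, with $\operatorname{dist}(\nu_i,h_*\mu_{\beta_i})\ge\varepsilon$. The lemmas give $\nu=h_*\mu_\beta=\lim h_*\mu_{\beta_i}$, a contradiction. □

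## 5. Time averages

For $j\ge1$, let $\mathcal U_j$ be the interior, relative to $\overline{\mathcal A}$, of the set of $\Psi$ with the following two properties.

(a) For every $\beta\in[-\infty,\infty]$, the set $\mathcal G(\beta,\Psi)$ has diameter at most $1/j$.

(b) There are $T\ge j$, an integer $n$, and a Borel set $B\subset\Omega$ depending only on $\Lambda_n$, such that $\lambda(B)\le\exp(-2^ja_n)$ and
$$\operatorname{dist}\Big(\mathcal E_T^\Psi(s),\ \bigcup_{\beta\in[-\infty,\infty]}\mathcal G(\beta,\Psi)\Big)\le\frac1j\quad\text{for all }s\notin B .$$

**Lemma 5.1.** *Let $\Phi\in\mathcal A$ have data $(\alpha,h)$ with $\alpha$ rational. Then $\Phi$ is a limit of interactions of the form (1.2) that belong to $\mathcal U_j$.*

*Proof.* Put $\varepsilon=1/(5j)$ and take $i_0$ with $2^{1-i_0}\le\varepsilon$. Apply Theorem 1.2 to $\mathcal F=\{f_i\circ h:i\le i_0\}$, obtaining a type $\mathbf v$.

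For an $\alpha$-circuit $k$ of this type, put $g=h\circ k$. Let $B'$ be the closed set of those $s$ for which no $\beta$ satisfies
$$|QU_kf(s)-\mu_\beta(f)|<2\varepsilon\quad\text{for all }f\in\mathcal F,$$
and let $B=g(B')$. By Remark 1.1, $B$ depends only on a box $\Lambda_n$, where *$n$ is determined by $i_0$, $h$ and $\mathbf v$, and not by $k$*. By Theorem 1.2 and Chebyshev's inequality,
$$\lambda(B)=\lambda(B')\le\varepsilon^{-2}\sum_{f\in\mathcal F}\|QU_kf-P_{\mathbf v}f\|_{L^2(\lambda)}^2 .$$
By Theorem 1.1, we can now choose $k$ so that $\lambda(B)\le\exp(-2^ja_n)$.

Take an irrational $\alpha'$ so close to $\alpha$ that $\Phi'$, given by (1.2), is as close to $\Phi$ as we wish and lies in an open neighborhood provided by Theorem 1.3. By (1.3) and (1.1), there is $T\ge j$ such that, for all $\Psi\in\overline{\mathcal A}$ near $\Phi'$,
$$\big|\mathcal E_T^\Psi(s)(f_i)-QU_k(f_i\circ h)(g^{-1}s)\big|<\varepsilon\qquad(s\in\Omega,\ i\le i_0).$$
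For $s\notin B$ this gives $\operatorname{dist}(\mathcal E_T^\Psi(s),h_*\mu_\beta)\le4\varepsilon$ for some $\beta$. Theorem 1.3 now yields (a) and (b) for all $\Psi$ near $\Phi'$. □

For $L,i,j\ge1$, let $\mathcal V_{L,i,j}$ be the set of $\Psi\in\overline{\mathcal A}$ for which there are $T>0$ and a continuous function $F$ on $\mathbb R$ with
$$\Big\|\frac1T\int_0^Tf_i\circ\varphi_t^\Psi\,dt-F(H_L^\Psi)\Big\|_{L^2(\Omega_L)}<\frac1j .\tag{5.1}$$
This set is open, by (1.1) and the continuity of $\Psi\mapsto H_L^\Psi$ in the supremum norm.

**Lemma 5.2.** *Lemma 5.1 remains true with $\mathcal V_{L,i,j}$ in place of $\mathcal U_j$.*

*Proof.* We work on $\Omega_L$, and put $E=\sum_y\eta_y$. A function fixed by all the $P_v$ is a function of the energies. As a distribution on the open cube of energies, it is annihilated by $\partial/\partial\eta_{(x,0)}-\partial/\partial\eta_{(x',1)}$ for all $x,x'$. So it is a function of $E$.

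By Halperin's theorem, the conditional expectation given $E$ is thus a strong limit of operators $P_{\mathbf v}$. By Theorem 1.1, there are an $\alpha$-circuit $k$ and a continuous function $F$ with
$$\|QU_k(f_i\circ h)-F(E)\|_{L^2(\Omega_L)}<1/j .$$
Put $g=h\circ k$. The functions $E\circ g^{-1}$ and $H_L^\Phi$ generate the same flow, so they differ by a constant, which we absorb into $F$. Then
$$\|Q(f_i\circ g)\circ g^{-1}-F(H_L^\Phi)\|_{L^2(\Omega_L)}<1/j .$$
This remains true with $H_L^{\Phi'}$ in place of $H_L^\Phi$ when $\alpha'$ is close to $\alpha$. For irrational $\alpha'$, (1.3) gives (5.1). □

## 6. Density and genericity

Let $\mathcal W_j$ be the open set of $\Psi\in\overline{\mathcal A}$ such that $\sup_s\rho(\varphi_t^\Psi s,s)<1/j$ for some $t\ge j$. It contains every element of $\mathcal A$ with rational $\alpha$, since such a flow is periodic. Let $\mathcal R$ be the intersection of all the sets $\mathcal U_j$, $\mathcal V_{L,i,j}$ and $\mathcal W_j$.

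**Lemma 6.1.** *The set $\mathcal R$ is a dense $G_\delta$-subset of $\overline{\mathcal A}$. Its elements with all terms $\Phi_n$ real-analytic are also dense.*

*Proof.* Enumerate the open sets defining $\mathcal R$ as $\mathcal O_1,\mathcal O_2,\dots$. Start from any element of $\mathcal A$ and any ball around it, in a complete metric on $\overline{\mathcal A}$.

At stage $m$, first make $\alpha$ rational, using (1.2) with $k=\mathrm{Id}$. Then enter $\mathcal O_m$, using Lemma 5.1 or 5.2 if necessary. Both changes can be made inside the current open ball. Around the new interaction choose a ball of radius less than $2^{-m}$, whose closure lies in $\mathcal O_m$ and in the previous ball.

The interactions converge to a point of $\mathcal R$. Each change adds an analytic term at a new index and leaves the earlier terms alone. So all the terms of the limit are analytic. □

Fix $\Phi\in\mathcal R$ from now on. By property (a), each $\mathcal G(\beta,\Phi)$ consists of one state $\gamma_\beta$, which is therefore translation invariant. The states $\gamma_{\pm\infty}$ are Dirac masses. By Lemma 4.1, the map $\beta\mapsto\gamma_\beta$ is continuous on $[-\infty,\infty]$. Its image $\Gamma$ is compact, and is the closure of $\{\gamma_\beta:\beta\in\mathbb R\}$.

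*Proof of Theorem B (i).* Let $T_j,n_j,B_j$ be given by property (b) of $\mathcal U_j$. Suppose that $\mathrm{Ent}_n(\nu)\le Ca_n$ for all $n$. The entropy inequality [KL, Appendix 1, Section 8] gives
$$\nu(B_j)\le\frac{\log2+\mathrm{Ent}_{n_j}(\nu)}{\log(1+1/\lambda(B_j))}\le(1+C)\,2^{-j}.$$
By the Borel–Cantelli lemma, $\nu$-almost every $s$ belongs to only finitely many $B_j$. For such $s$ we have $\operatorname{dist}(\mathcal E_{T_j}^\Phi(s),\Gamma)\to0$. □

*Proof of Theorem A.* Let $\nu$ be regular and stationary. By Birkhoff's theorem, $\mathcal E(s)=\lim_{T\to\infty}\mathcal E_T^\Phi(s)$ exists $\nu$-almost everywhere, and
$$\nu=\int\mathcal E(s)\,\nu(ds).\tag{6.1}$$
By Theorem B (i), $\mathcal E(s)\in\Gamma$ almost everywhere. So $\nu=\int\gamma_\beta\,\pi(d\beta)$ for a probability measure $\pi$ on $[-\infty,\infty]$. A regular state has no atoms, so $\pi(\{\pm\infty\})=0$. This proves (ii).

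Now let $\beta\in\mathbb R$. Since $|H_{\Lambda_n}|\le C|\Lambda_n|$, the marginal of $\gamma_\beta$ on $\Lambda_n$ has density at most $e^{2C|\beta||\Lambda_n|}$. So $\gamma_\beta$ is regular.

For an interaction in $\mathcal A$, the Gibbs state $h_*\mu_\beta$ is stationary. Approximating $\Phi$ by such interactions, and using Lemma 4.1 and (1.1), we see that $\gamma_\beta$ is stationary.

A unique Gibbs state is tail trivial, and hence extreme among the translation invariant states [G, Chapters 7 and 14]. Formula (6.1) with $\nu=\gamma_\beta$ represents it as an average of translation invariant states. Hence $\mathcal E(s)=\gamma_\beta$ for $\gamma_\beta$-almost every $s$, which is ergodicity for the flow. □

*Proof of Theorem B (ii).* For translation invariant $\nu$, the entropy per site satisfies
$$\mathrm{ent}(\nu):=\lim_n\frac{\mathrm{Ent}_n(\nu)}{|\Lambda_n|}=\sup_n\frac{\mathrm{Ent}_n(\nu)}{|\Lambda_n|},$$
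and is convex and lower semicontinuous [G, Chapter 15].

If $\Psi\in\mathcal A$, then $\varphi_t^\Psi$ is a circuit. It preserves $\lambda$, and relative entropy does not increase under maps. So Remark 1.1 gives $\mathrm{Ent}_n((\varphi^\Psi_t)_*\nu)\le\mathrm{Ent}_{n+l}(\nu)$, with $l$ independent of $n$. Thus $\mathrm{ent}((\varphi_t^\Psi)_*\nu)\le\mathrm{ent}(\nu)$. By (1.1) and lower semicontinuity, the same holds for $\Phi$.

Every limit point of the time averages of $\nu$ is therefore a stationary state with entropy per site at most $\mathrm{ent}(\nu)$. It is regular, and Theorem A applies. □

*Proof of Theorem C.* Let $J$ be the orthogonal projection of $L^2(\Omega_L)$ onto the flow invariant functions. Applying $J$ inside the norm in (5.1), we get $\|Jf_i-F(H_L)\|<1/j$. Since $j$ is arbitrary, $Jf_i$ is a function of $H_L$. The restrictions of the $f_i$ span a dense subspace of $L^2(\Omega_L)$, and the theorem follows. □

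We close with a remark on time averaging. Since $\Phi\in\bigcap_j\mathcal W_j$, there are times $t_j\to\infty$ for which $\varphi^\Phi_{t_j}$ converges uniformly to the identity on $\Omega$. Consequently $(\varphi_t^\Phi)_*\nu$ converges as $t\to\infty$ only when $\nu$ is stationary, and no $\gamma_\beta$ with $\beta\in\mathbb R$ is mixing in time. So the averages in Theorem B cannot be removed, and the ergodic hypothesis for an infinite system does not imply mixing.
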